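\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wh}{\widehat}
\newcommand{\pd}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hol}{\operatorname{hol}}
\newcommand{\re}{\operatorname{Re}}
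\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Formal maps at points of infinite type]{Formal maps of real submanifolds\\ at points of infinite type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32H02, 32V40, 32V35, 13B40}

\begin{abstract}
Let $M\subset\C^N$ be a connected generic real-analytic submanifold which is of finite type somewhere. We prove that Artin approximation for formal CR maps from $M$ can fail only in codimension one. If the locus of infinite type has codimension at least two in the complexification of $(M,p)$, then every formal map from $(M,p)$ into any real-analytic set is a limit of convergent ones. In particular, formal and biholomorphic equivalence coincide at $p$. When the CR orbit of $p$ has codimension one we obtain a necessary and sufficient condition, which decides the question for every hypersurface that is not Levi-flat. We also prove that formal equivalences converge at all points, CR singularities included, for nondegenerate real-algebraic submanifolds and for general real-analytic submanifolds of dimension greater than $N$.
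\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M\subset\C^N$ be a connected real-analytic submanifold and $p\in M$. Let $(M',p')$ be a germ of a real-analytic subset of $\C^{N'}$, whose ideal is generated by the components of $\rho'(Z',\bar Z')$. A formal holomorphic map $H\colon(\C^N,p)\to(\C^{N'},p')$ \emph{sends $M$ into $M'$} if the formal series $\rho'(H(Z),\overline{H(Z)})$ restricts to zero on $M$. It is a \emph{formal equivalence} if moreover it is invertible and $M'$ is a submanifold with $\dim M'=\dim M$. We say that $(M,p)$ has the \emph{approximation property} if, for all $(M',p')$, all formal $H$ sending $M$ into $M'$ and all $k$, some convergent map sending $M$ into $M'$ has the same $k$-jet at $p$ as $H$. We call $M$ \emph{somewhere of finite type} if it is generic and of finite type at one point at least. Standard CR terminology is as in \cite{BER}.

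Baouendi, Rothschild and Zaitsev \cite{BRZ} proved that formal equivalences can be approximated by biholomorphic ones outside a subvariety $V_1\cup V_2\cup V_3$ of $M$. Here $V_1$ consists of the CR singular points, and $V_2$ and $V_3$ of the points where the degeneracy and the codimension of the CR orbits jump. If $M$ is generic and somewhere of finite type, $V_3$ is the set of points of infinite type. Kossovskiy and Shafikov \cite{KS} showed that approximation can fail there. Our main result is that such a failure, in any codimension and for any target, requires a complex hypersurface in a very special position.

\begin{Thm}\label{A}
Let $M\subset\C^N$ be a connected generic real-analytic submanifold, somewhere of finite type, and let $p\in M$. Assume that there is no germ of a holomorphic function $f\not\equiv0$ with $f(p)=0$ such that $f/\bar f$, restricted to $M$, extends real-analytically near $p$. Then $(M,p)$ has the approximation property.

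More precisely, every formal map $H$ sending $(M,p)$ into a real-analytic set $M'$ can be written as $H(Z)=\cH(Z,\wh\eta(Z))$. Here $\wh\eta\colon(\C^N,p)\to(\C^l,0)$ is formal, and $\cH$ is convergent and sends $M\times\C^l$ into $M'$. In particular $H$ converges if $M'$ contains no complex curve.
\end{Thm}

In \S\ref{sigma} we define a complex-analytic subset $\Sigma$ of the complexification of $M$, whose set of real points is $V_3$. The hypothesis of Theorem~\ref{A} says exactly that $\Sigma$ has codimension at least two at $p$. In codimension one we have the following criterion.

\begin{Thm}\label{B}
Let $M\subset\C^N$ be a connected generic real-analytic submanifold, somewhere of finite type. Assume that the local CR orbit of $p$ has codimension one in $M$. The following are equivalent:
\begin{enumerate}
\item[(i)] $(M,p)$ has the approximation property;
\item[(ii)] there is no germ of a holomorphic function $f\not\equiv0$ with $f(p)=0$ such that $\im(1/f)$, restricted to $M$, extends real-analytically near $p$.
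\end{enumerate}
When they hold, so do all the conclusions of Theorem~\ref{A}.
\end{Thm}

Near a point of infinite type, a hypersurface which is not Levi-flat is given in normal coordinates by
\begin{equation}\label{normal}
\im w=(\re w)^\ell\,\phi(z,\bar z,\re w),\qquad \phi(z,0,u)\equiv0,\quad\phi(z,\bar z,0)\not\equiv0.
\end{equation}
It is then called $\ell$-nonminimal at that point.

\begin{Cor}\label{hyp}
A connected real-analytic hypersurface in $\C^N$ which is not Levi-flat has the approximation property at $p$ if and only if it is of finite type or $1$-nonminimal at $p$.
\end{Cor}

Thus $\im w=|z|^2(\re w)^\ell$ lacks the approximation property at $0$ for every $\ell\ge2$. In contrast, the submanifold of $\C^4$ given by
\begin{equation}\label{ex}
\im w_1=|z_1|^2(\re w_2)^\ell,\qquad \im w_2=|z_2|^2(\re w_1)^\ell
\end{equation}
has it for every $\ell\geq1$, although it contains the complex plane $w=0$ (Remark~\ref{exrem}).

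For equivalences the method also reaches CR singular points. Let $\hol(M,q)$ denote the space of germs at $q$ of holomorphic vector fields whose real part is tangent to $M$.

\begin{Thm}\label{C}
Let $M\subset\C^N$ be a connected real-analytic submanifold which is generic, finitely nondegenerate and of finite type at some point. Let $p$ be any point of $M$, possibly CR singular. Every formal equivalence between $(M,p)$ and a germ of a real-analytic submanifold converges, provided that one of the following holds:
\begin{enumerate}
\item[(i)] $\Sigma$ has codimension at least two at $p$;
\item[(ii)] $M$ is real-algebraic;
\item[(iii)] $\hol(M,q)=0$ for all $q$ in some nonempty open subset of $M$.
\end{enumerate}
\end{Thm}

So a general submanifold of dimension greater than $N$ needs no exceptional set, and this can be certified at a single point.

\begin{Cor}\label{gen}
Let $N<m<2N$. There are an integer $k$ and a proper real-algebraic subset $B$ of the space of $k$-jets at $0$ of maps $\R^m\to\C^N$ with the following property. If a connected real-analytic $m$-dimensional submanifold $M\subset\C^N$ has one local parametrization whose $k$-jet is not in $B$, then all formal equivalences at all points of $M$ converge.
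\end{Cor}

An invertible formal map is a \emph{$k$-equivalence} if it satisfies the equation of a formal equivalence up to terms of order $k$ and higher. We recover the full conclusion of \cite[Theorem 1.1]{BRZ}.

\begin{Cor}\label{keq}
Suppose that $(M,p)$ satisfies the hypotheses of Theorem~\ref{A}, those of Theorem~\ref{B} together with {\rm(ii)}, or those of Theorem~\ref{C}. For every germ $(M',p')$ of a real-analytic submanifold and every $\kappa$ there is $k$ such that each $k$-equivalence between $(M,p)$ and $(M',p')$ has the $\kappa$-jet of a biholomorphic equivalence.
\end{Cor}

The subject goes back to Chern and Moser \cite{CM} and, for CR singular points, to Moser and Webster \cite{MW}, whose divergent examples have $m=N=2$. At points of finite type, convergence and approximation theorems were proved by Baouendi, Ebenfelt and Rothschild \cite{BER00}, by Baouendi, Mir and Rothschild \cite{BMR} for all equivalences, by Meylan, Mir and Zaitsev \cite{MMZ} for algebraic targets, and by Lamel and Mir \cite{LM} for targets without complex curves. The problem for general targets is discussed in Mir's survey \cite{Mi14}. Points of finite type are included in Theorem~\ref{A}, but our concern is with the remaining points. There the Segre sets, on which those proofs rest, have empty interior.

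At such points Mir \cite{Mi16} treated orbits of constant codimension one and partially algebraic targets. For equivalences of hypersurfaces in $\C^2$, convergence was proved by Juhlin and Lamel \cite{JL} in the $1$-nonminimal case, and by Ebenfelt, Kossovskiy and Lamel \cite{EKL} under a Fuchsian condition. Kossovskiy, Lamel and Stolovitch \cite{KLS} proved it for pairs of real-algebraic Levi-nonflat hypersurfaces in $\C^2$, as conjectured by Mir. Theorem~\ref{C}(ii) extends this to all dimensions and codimensions, to CR singular points and to analytic targets. We do not obtain a necessary and sufficient condition for the approximation property when $\Sigma$ contains a hypersurface through $p$ and the orbit of $p$ has codimension at least two.

The proof does not use Segre sets. We attach to $H$ a module of differentials, which records the analytic relations among the derivatives of $H$ and $\bar H$. The part common to $H$ and $\bar H$ is trivial along both Segre foliations. It is therefore a connection of finite rank, and it can be singular only along hypersurfaces invariant under both foliations. When it is regular, the first integrals of an associated Pfaffian system converge after a blow-up. Gabrielov's rank theorem then carries the information back to $p$.

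Several ideas are borrowed. Differentials are used to control relations among power series as in Ax \cite{Ax}. The Zariski closure of the graph and holomorphic deformations of a formal map appear in \cite{MMZ} and \cite{LM}. That regularity is tested in codimension one is a principle of Deligne \cite{De}, and that a regular linearization forces convergence is due to Malgrange \cite{Ma}.

In \S\ref{sigma}--\S\ref{red} we construct $\Sigma$ and reduce the approximation statements to a technical theorem, which is proved in \S\ref{mod}--\S\ref{end}. The necessity in Theorem~\ref{B} is shown in \S\ref{fail}, and the results on equivalences in \S\ref{equiv}.

\section{Construction of the subvariety $\Sigma$}\label{sigma}

Let $\pi,\pi'$ be two germs of holomorphic maps on $(\C^m,0)$. Denote by $\cL$ and $\cL'$ the modules of germs of holomorphic vector fields annihilating $\pi$ and $\pi'$ respectively, and by $\fg$ the Lie algebra generated by $\cL\cup\cL'$. Let $I_\Sigma\subset\C\{x\}$ be the ideal generated by the determinants of $m$-tuples of elements of $\fg$, and let $\Sigma$ be its zero set. \emph{We always assume that $I_\Sigma\ne0$.}

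The pair attached to $(M,p)$ is obtained as follows. Take $p=0$, let $\pi$ be the complexification of a parametrization $(\R^m,0)\to(M,0)$, and put $\pi'=\bar\pi$. Here and below, a bar on a power series conjugates its coefficients. Then $\cL$ consists of the complexified $(0,1)$ vector fields of $M$. If $M$ is somewhere of finite type, then $I_\Sigma\neq0$ and $\Sigma\cap\R^m=V_3$ by \cite[\S2]{BRZ}. If $M$ is generic, $\pi$ is a submersion. We can then use coordinates $x=(Z,\chi)$ with $\pi(x)=Z$, in which $\cL$ is generated by the $\pd_{\chi_j}$.

\begin{Def}\label{tame}
The pair $(\pi,\pi')$ is \emph{tame} if one of the following holds.
\begin{enumerate}
\item[(a)] $\Sigma$ is empty or has codimension at least two.
\item[(b)] In suitable coordinates $\Sigma=\{x_1=0\}$, the elements of $\fg$ are tangent to $\Sigma$ and span $T_0\Sigma$, and there is no holomorphic germ $\varphi$ on $\Sigma$ such that
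\begin{equation}\label{phi}
L\varphi=(Lx_1/x_1)|_\Sigma\qquad\text{for all }L\in\cL\cup\cL'.
\end{equation}
\end{enumerate}
In case (b) we always use such coordinates.
\end{Def}

Tameness is preserved if we add variables $s$ and replace the pair by $(\pi(x),s)$, $\pi'(x)$. Indeed, this adds the fields $\pd_{s_j}$ to $\cL'$, so $\Sigma$ becomes a product and a solution of \eqref{phi} cannot depend on $s$.

\begin{Lem}\label{ideal}
An ideal of $\C[[X,\chi]]$ which is stable under the $\pd_{\chi_j}$ is generated by the series $g(X,0)$, where $g$ runs through the ideal.
\end{Lem}

\begin{proof}
Ideals are closed in the Krull topology, and
$$g(X,0)=\sum_\beta\frac{(-\chi)^\beta}{\beta!}\,\pd_\chi^\beta g,\qquad g=\sum_\beta\frac{\chi^\beta}{\beta!}\,(\pd_\chi^\beta g)(X,0).\qedhere$$
\end{proof}

A prime $f\in\C[[x]]$ is called \emph{$\cL$-invariant} if $Lf\in(f)$ for all $L\in\cL$, and similarly for $\cL'$.

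\begin{Lem}\label{primes}
A prime which is both $\cL$-invariant and $\cL'$-invariant divides every element of $I_\Sigma$. Hence there is no such prime in case {\rm(a)}, and $x_1$ is the only one, up to a unit, in case {\rm(b)}.
\end{Lem}

\begin{proof}
Some $\pd_if$ has lower order than $f$, so $df$ is a nonzero covector over the domain $\C[[x]]/(f)$. It annihilates $\fg$, which gives the first assertion. In case (a) the elements of $I_\Sigma$ have no common formal factor, since completion preserves height. In case (b), $I_\Sigma$ contains a power of $x_1$.
\end{proof}

\begin{Pro}\label{geom}
Let $M$ be generic and somewhere of finite type. The hypothesis of Theorem~\ref{A} is equivalent to {\rm(a)}. If the orbit of $p$ has codimension one and condition {\rm(ii)} of Theorem~\ref{B} holds, then {\rm(b)} holds.
\end{Pro}

\begin{proof}
We write $f$ and $\bar f$ for $f\circ\pi$ and $\bar f\circ\bar\pi$. If $f/\bar f$ is analytic, it has modulus one on $M$ and is therefore a unit. The prime factors of $f$ are then invariant under $\cL$ and $\cL'$, so (a) fails.

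The ideal $I_\Sigma$ is stable under $\fg$, by the formula for the Lie derivative of an $m$-vector. Hence $\fg$ is tangent to each component of $\Sigma$. Suppose that (a) fails. By Lemma~\ref{ideal}, the union of the hypersurface components of $\Sigma$ has a reduced equation of the form $w(Z)=0$. This union is invariant under conjugation, so $w/\bar w$ is a unit. This proves the first assertion.

Now let the orbit have codimension one. Its complexification is a smooth hypersurface on which $\fg$ is transitive. It lies in every component of $\Sigma$, so it equals $\Sigma$, and we may take $x_1=Z_1=w$. Suppose that $\varphi$ solves \eqref{phi}. Then $\cL\varphi=0$, so $\varphi$ is the restriction of a holomorphic function $a(Z)$. For $f=we^{-a}$ we have $Lf/f=0$ on $\Sigma$ for all $L\in\cL\cup\cL'$. By conjugation the same holds for $\bar f$. Thus the unit $f/\bar f$ is constant on $\Sigma$. After multiplying $f$ by a constant, it equals $1$ there. Then $1/f-1/\bar f$ is holomorphic, contrary to (ii).
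\end{proof}

\begin{Rem}\label{exrem}
Suppose that $f(0)=0$ and that $f/\bar f$ is a unit on the complexification of \eqref{ex}. Setting $\bar z=0$ shows that $\{f=0\}=\C^2\times C$ for a germ $C$ of a curve in the $w$-plane, invariant under conjugation. Setting $z_2=\bar z_2=0$ shows that $C$ is invariant under $w_2^\ell\pd_{w_1}$, so $C=\{w_2=0\}$. By symmetry $C=\{w_1=0\}$, a contradiction. Hence Theorem~\ref{A} applies to \eqref{ex}.
\end{Rem}

\section{Gabrielov and P\l oski theorems}

We shall use the following two results. Part (i) of the first is Gabrielov's rank theorem \cite{Ga}, of which a complete proof is given in \cite{BCR}. For part (ii) see also \cite{EH}.

\begin{Thm}\label{gab}
Let $\psi\colon(\C^a,0)\to(\C^b,0)$ be a holomorphic germ of generic rank $r$, and let $\fa=\{g\in\C[[X]]:g\circ\psi=0\}$. Then $\dim\C[[X]]/\fa\ge r$, and the following hold.
\begin{enumerate}
\item[(i)] If $\dim\C[[X]]/\fa=r$, then $\fa$ is generated by convergent series.
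\item[(ii)] If $r=b$, then $\fa=0$, and a formal series $g$ converges whenever $g\circ\psi$ does.
\end{enumerate}
\end{Thm}

\begin{Thm}[\cite{Pl}]\label{plo}
Let $\wh Y(X)$ be a formal solution, with $\wh Y(0)=0$, of a system of convergent equations $g_j(X,Y)=0$. There are a convergent solution $Y(X,\lambda)$, depending on additional variables $\lambda$, and a formal $\wh\lambda(X)$, both vanishing at $0$, such that $\wh Y(X)=Y(X,\wh\lambda(X))$.
\end{Thm}

The system in Theorem~\ref{plo} may be infinite, since $\C\{X,Y\}$ is Noetherian.

\section{Reduction to approximation after a blow-up}\label{red}

Let $F(x)$ and $G(x)$ be tuples of formal series vanishing at $0$, and write $jG=(\pd^\beta G)_{|\beta|\geq0}$. A \emph{relation of $F$ over $G$} is a function $h$ such that $h(x,F,jG)=0$. We require $h$ to be a convergent series in the arguments $x,F,G$ and a polynomial in finitely many derivatives of $G$ of positive order.

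\begin{Thm}[Main Technical Theorem]\label{tech}
Let $(\pi,\pi')$ be a tame pair on $(\C^m,0)$. Assume that $\cL F=0$ and $\cL'G=0$, and let $h_1,\dots,h_l$ be relations of $F$ over $G$. Then there is a holomorphic germ $\sigma\colon(\C^m,0)\to(\C^m,0)$ of generic rank $m$ with the following property. For every $k$ there is a convergent $F^c$ which has the same $k$-jet as $F\circ\sigma$ and satisfies
$$h_i\big(\sigma,F^c,(jG)\circ\sigma\big)=0,\qquad 1\le i\le l.$$
\end{Thm}

Note that $G$ is not changed in this statement.

\begin{proof}[Proof of Theorem~\ref{A} and of {\rm(ii)}$\Rightarrow${\rm(i)} in Theorem~\ref{B}]
By Proposition~\ref{geom} the pair attached to $(M,0)$ is tame, and we use nothing else. Take $p'=0$, coordinates $x=(Z,\chi)$, and $F=H\circ\pi$, $G=\bar H\circ\bar\pi$. Let $J$ be the set of all relations of $F$ over $G$. It contains the components of $\rho'$. For $h\in J$ put $\wh h(x,Z')=h(x,Z',jG(x))$, and let $\wh J\subset\C[[x,Z']]$ be the ideal generated by these series.

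Since $\pd_\chi F=0$, differentiating a relation with respect to $\chi$ gives a relation. So $\wh J$ is stable under the $\pd_{\chi_j}$. By Lemma~\ref{ideal}, it is generated by the ideal
$$\wh I=\big(\wh h|_{\chi=0}:h\in J\big)\subset\C[[Z,Z']].$$

\smallskip\noindent\emph{Step 1: a formal deformation of $H$.}
Let $c$ be the generic rank of the family of gradients $\wh h_{Z'}(x,H(Z))$, $h\in J$, and put $\nu=N'-c$. Since $\wh I$ generates $\wh J$, the rank is still $c$ on $\chi=0$. Choose $h_1,\dots,h_c\in J$ and a $c\times c$ minor $\Delta$ of their Jacobian matrix in $Z'$ which is nonzero for $Z'=H(Z)$, $\chi=0$.

For each of the $\nu$ variables $Z'_j$ not used in $\Delta$, let $\xi_jh$ be the Jacobian determinant of $(h,h_1,\dots,h_c)$ with respect to $Z_j'$ and the variables of $\Delta$. By the definition of $c$ we have $\xi_jJ\subset J$. Substituting $jG$ and setting $\chi=0$, we obtain formal vector fields $\wh\xi_j$ in the $Z'$ directions which preserve $\wh I$. Put
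$$\Phi(Z,s)=\Big(\exp\big({\textstyle\sum} s_j\wh\xi_j\big)Z'\Big)\Big|_{Z'=H(Z)},\qquad s\in\C^\nu.$$
Then $\Phi(Z,0)=H(Z)$, the matrix $\Phi_s$ has generic rank $\nu$, and $\wh I$ is contained in the prime ideal
$$\fa=\{g\in\C[[Z,Z']]:g(Z,\Phi(Z,s))=0\}.$$

The map $(Z,s)\mapsto(Z,\Phi)$ has generic rank $N+\nu$, so $\fa$ has height at most $c$. On the other hand, the $c$ elements $\wh h_i|_{\chi=0}$ of $\fa$ have independent differentials modulo $\fa$. Hence the height is $c$, and these elements generate $\fa$ after localization at $\fa$. In particular there is $g_0\notin\fa$ with $g_0\fa\subset\wh I$.

\smallskip\noindent\emph{Step 2: $\fa$ is generated by convergent series.}
Choose finitely many $h\in J$ whose $\wh h$ generate $\wh J$. They are also relations of $\Phi(\pi(x),s)$ over $G(x)$. Apply Theorem~\ref{tech} to them, in the variables $(x,s)$ and for the tame pair $(\pi(x),s)$, $\bar\pi(x)$. We obtain $\sigma=(\sigma_x,\sigma_s)$ and a convergent $F^c$.

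The convergent map $\psi=(\pi\circ\sigma_x,F^c)$ annihilates $\wh I$. Its $k$-jet is that of $(\pi(x),\Phi(\pi(x),s))\circ\sigma$. For large $k$ we therefore have $g_0\circ\psi\ne0$, and the generic rank of $\psi$ is at least $N+\nu$. It follows that $\psi$ annihilates $\fa$. Since $\fa$ is prime and $\dim\C[[Z,Z']]/\fa=N+\nu$, the rank is exactly $N+\nu$ and $\fa$ is the ideal of all formal series annihilated by $\psi$. Theorem~\ref{gab}(i) proves the claim.

\smallskip\noindent\emph{Step 3: reality.}
Apply Theorem~\ref{plo} to convergent generators of $\fa$. This gives $H(Z)=Y(Z,\wh\lambda(Z))$, where $Y$ is convergent and $(Z,Y(Z,\lambda))$ annihilates $\fa$. As $\rho'\in J$, we obtain
\begin{equation}\label{half}
\rho'\big(Y(\pi(x),\lambda),\bar H(\bar\pi(x))\big)=0\qquad\text{identically in }(x,\lambda).
\end{equation}
Now use coordinates $x=(\zeta,z)$ with $\bar\pi(x)=\zeta$, and expand $\rho'(Y(\pi(x),\lambda),\bar Y(\zeta,\mu))$ in powers of $(z,\lambda)$. The coefficients are convergent series in $(\zeta,\mu)$. By \eqref{half} they vanish when $\mu$ is the conjugate series of $\wh\lambda$, evaluated at $\zeta$.

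Applying Theorem~\ref{plo} again and conjugating, we find a convergent $\Lambda$ and a formal $\wh\eta$ such that $\wh\lambda(Z)=\Lambda(Z,\wh\eta(Z))$ and all these coefficients vanish for $\mu=\bar\Lambda(\zeta,\eta')$. The map $\cH(Z,\eta)=Y(Z,\Lambda(Z,\eta))$ then satisfies
$$\rho'\big(\cH(\pi(x),\eta),\bar\cH(\bar\pi(x),\eta')\big)=0,\qquad H(Z)=\cH(Z,\wh\eta(Z)).$$
Truncating $\wh\eta$ gives the approximation property. If $M'$ contains no complex curve, then $\cH(Z,\cdot)$ is constant for $Z\in M$. As $M$ is generic, it is constant for all $Z$, and $H$ converges.
\end{proof}

\section{Differential modules trivial along two foliations}\label{mod}

Let $\cM$ and $\wh K$ be the fraction fields of $\C\{x\}$ and $R=\C[[x]]$. Let $K$ be a field between them which is stable under the $\pd_i$. By a \emph{module} we mean a $K$-vector space with commuting operators $\nabla_1,\dots,\nabla_m$ satisfying the Leibniz rule. This is the same as a left module over the Noetherian ring $K\langle\pd_1,\dots,\pd_m\rangle$. For $L=\sum a_i\pd_i$ we put $\nabla_L=\sum a_i\nabla_i$.

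A vector is \emph{$\cL$-horizontal} if it is annihilated by $\nabla_L$ for all $L\in\cL$. A module is \emph{$\cL$-trivial} if such vectors span it over $K$. It is \emph{doubly trivial} if it is both $\cL$-trivial and $\cL'$-trivial.

\begin{Lem}\label{triv}
A module generated by $\cL$-horizontal vectors is $\cL$-trivial. Submodules, quotients and tensor products of $\cL$-trivial modules are $\cL$-trivial, and so are the duals of finite-dimensional ones.
\end{Lem}

\begin{proof}
Complete a maximal independent set of components $\pi_i$ of $\pi$ by functions $\chi_j$ to a system with nonzero Jacobian determinant. The dual meromorphic vector fields $\pd_{\pi_i},\pd_{\chi_j}$ commute, and the $\pd_{\chi_j}$ span the same space over $\cM$ as $\cL$. So the $\pd_{\pi_i}$ preserve horizontal vectors, which proves the first assertion.

Given a submodule, fix a horizontal basis of the ambient module and intersect the submodule with the span of finitely many basis vectors. The intersection is stable under $\nabla_L$ for $L\in\cL$. The vectors of its reduced echelon basis are horizontal, because their derivatives lie in the intersection and have zero pivot coordinates. The other assertions are immediate.
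\end{proof}

\begin{Pro}\label{finite}
A finitely generated doubly trivial module has finite dimension over $K$.
\end{Pro}

\begin{proof}
A finite set of generators defines a filtration by order of differentiation. The associated graded module is finitely generated over the polynomial ring $K[\xi_1,\dots,\xi_m]$ of symbols. The radical of its annihilator does not depend on the generators, and by Gabber's theorem \cite{Gb} it is closed under the Poisson bracket.

Taking $\cL$-horizontal generators, we see that this radical contains the symbols of the elements of $\cL$. The same holds for $\cL'$, and hence for $\fg$. Since $I_\Sigma\ne0$, the radical contains every $\xi_i$. So the graded module has finite dimension.
\end{proof}

Let $\ord$ be the valuation on $\wh K$ given by the order at the origin, and let $E=\sum x_i\pd_i$. Then $\ord Eg\ge\ord g$ for all $g$. We call a finite-dimensional module \emph{regular} if it has a basis in which the matrix of $\nabla_E$ has entries of order $\ge0$. Equivalently, the sequence $(\nabla_E^j\omega)_{j\geq0}$ is bounded for every $\omega$ in some basis, and then for every $\omega$. Here bounded means that the orders of the coordinates are bounded below. The equivalence holds because bounded sequences of this kind span a $\nabla_E$-stable lattice over the valuation ring.

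Regularity is unaffected by enlarging $K$, and it passes to submodules and quotients. It also passes to extensions: multiply a lifted basis of the quotient by a high power of $x_1$.

We shall need the Levelt--Turrittin decomposition at the generic point of a divisor; see \cite{An} or \cite[\S2]{Ke}. Let $k_0$ be the fraction field of $\C[[x_2,\dots,x_m]]$, so that $\wh K\subset k_0((x_1))$.

\begin{Thm}\label{LT}
After extension of scalars to $k_1((x_1^{1/n}))$, for some $n$ and some finite extension $k_1$ of $k_0$, a finite-dimensional module becomes a direct sum of submodules $\cN_q$, indexed by finitely many $q\in k_1((x_1^{1/n}))$. Each $\cN_q$ has a $k_1[[x_1^{1/n}]]$-lattice which is stable under $\nabla_L-Lq$ for $L=x_1\pd_1,\pd_2,\dots,\pd_m$.
\end{Thm}

\begin{Pro}\label{reg}
If the pair $(\pi,\pi')$ is tame, then every finite-dimensional doubly trivial module $\cN$ is regular.
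\end{Pro}

\begin{proof}
We may take $K=\wh K$. Let $e$ be an $\cL$-horizontal basis and $e'$ an $\cL'$-horizontal basis. For each prime $f$ of $R$ we construct a lattice $\Lambda_f\subset\cN$ over the local ring $R_{(f)}$ which is stable under $\nabla_E$.

Suppose first that $Lf\notin(f)$ for some $L\in\cL$. Let $\varpi$ be the matrix of connection forms in the basis $e$. Then $\iota_L\varpi=0$, and flatness gives $\operatorname{Lie}_L\varpi=\iota_Ld\varpi=0$. If $\varpi=f^{-j}\varpi_0$ with $j\ge1$ and $\varpi_0$ defined over $R_{(f)}$, it follows that
$$j\,(Lf)\,\varpi_0=f\operatorname{Lie}_L\varpi_0,$$
so $f$ divides $\varpi_0$. Hence $\varpi$ has no pole along $f$, and we take $\Lambda_f=R_{(f)}e$. If $f$ is $\cL$-invariant but not $\cL'$-invariant, we take $\Lambda_f=R_{(f)}e'$ for the same reason.

By Lemma~\ref{primes} there remains only $f=x_1$ in case (b). Let $v$ be the $x_1$-adic valuation, and apply Theorem~\ref{LT}. The elements of $\fg$ are tangent to $\Sigma$, so they do not decrease $v$. For $L\in\cL\cup\cL'$, computing in the basis $e$ or $e'$ shows that the iterates of $\nabla_L$ on any vector are $v$-bounded. If $v(Lq)$ were negative for some $\cN_q\neq0$, each application of $\nabla_L$ would lower the valuation on $\cN_q$ by $|v(Lq)|$. Hence $v(Lq)\ge0$.

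Assume that some $q$ has a leading term $ax_1^{-\gamma}$ with $\gamma>0$ and $a\in k_1\setminus\{0\}$. Then $v(L(ax_1^{-\gamma}))>-\gamma$ for $L\in\cL\cup\cL'$, and therefore for all $L\in\fg$. This means that
$$La/(\gamma a)=(Lx_1/x_1)|_\Sigma,\qquad L\in\fg,$$
where $L$ acts on $a$ through its restriction to $\Sigma$. As $\fg$ spans $T_0\Sigma$, the closed form $da/(\gamma a)$ has holomorphic coefficients on $\Sigma$. A holomorphic primitive solves \eqref{phi}, which is excluded. Thus $v(q)\geq0$ for all $q$, and the iterates of $\nabla_E$ on $e$ are $v$-bounded. We let $\Lambda_{x_1}$ be their span over $R_{(x_1)}$.

We have $\Lambda_f=R_{(f)}e$ for all but finitely many primes. Since $R$ is factorial, $\Lambda=\bigcap_f\Lambda_f$ satisfies $gRe\subset\Lambda\subset g^{-1}Re$ for some nonzero $g\in R$. As $\Lambda$ is stable under $\nabla_E$, the iterates of $\nabla_E$ on the basis $ge$ are bounded for $\ord$.
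\end{proof}

\section{The module of differentials of a formal map}\label{diff}

Let $F,G$ be formal tuples vanishing at $0$, with $\cL F=0$ and $\cL'G=0$. Put $u=(F,G)$. Introduce vectors of variables $U_\beta$, corresponding to the derivatives $\pd^\beta u$, and the rings
$$\cO_r=\C\{x,U_0\}\big[U_\beta:1\le|\beta|\le r\big].$$
Let $\fp_r$ be the kernel of the substitution $\cO_r\to R$, $U_\beta\mapsto\pd^\beta u$. Let $K_r\subset\wh K$ be the fraction field of the image, and put $K=\bigcup K_r$.

From now on $d$ denotes the differential in the variables $U$, \emph{with $x$ held fixed}. Let $\Omega_r$ be the $K_r$-vector space generated by the components of the $dU_\beta$, $|\beta|\le r$, subject to the relations $dh=0$ for $h\in\fp_r$. Its dual is the Lie algebra of those derivations of $K_r$ which annihilate $x$ and obey the chain rule on $\cO_r$. Any such derivation extends to $K_{r+1}$, since the characteristic is zero and the new variables enter polynomially. Hence $K_{r+1}\otimes\Omega_r\to\Omega_{r+1}$ is injective. We put $\Omega=\bigcup_r K\otimes_{K_r}\Omega_r$.

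The exterior derivative induces maps $d\colon K\to\Omega$ and $d\colon\Omega\to\bigwedge^2\Omega$. Total differentiation with respect to $x_i$ maps $\fp_r$ into $\fp_{r+1}$. Therefore
$$\nabla_i(g\,dh)=(\pd_ig)\,dh+g\,d(\pd_ih)$$
makes $\Omega$ a module in the sense of \S\ref{mod}, and $\nabla_i$ commutes with $d$.

Let $\cA$ and $\cB$ be the submodules generated by the components of $dF$ and $dG$ respectively. Then $\Omega=\cA+\cB$ is finitely generated. By Lemma~\ref{triv}, $\cA$ is $\cL$-trivial and $\cB$ is $\cL'$-trivial. Hence
$$\cC=\cA\cap\cB$$
is doubly trivial, and it has finite dimension by Proposition~\ref{finite}.

The Pfaffian system $\cC$ need not be integrable, so we enlarge it to its Cartan system. We have $\Omega/\cC=\cA/\cC\oplus\cB/\cC$. The map
$$\delta\colon\cC\to{\textstyle\bigwedge^2}(\Omega/\cC),\qquad\omega\mapsto d\omega\bmod\cC,$$
is $K$-linear and commutes with the $\nabla_i$. Both $\cA$ and $\cB$ are spanned by exact forms, so $d\cC$ lies in both $\Omega\wedge\cA$ and $\Omega\wedge\cB$. Thus $\delta\cC\subset(\cA/\cC)\otimes(\cB/\cC)$. Let $\cA_1\subset\cA/\cC$ and $\cB_1\subset\cB/\cC$ be the smallest subspaces with $\delta\cC\subset\cA_1\otimes\cB_1$. We define $\cE\subset\Omega$ to be the inverse image of $\cA_1\oplus\cB_1$.

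\begin{Pro}\label{cartan}
The space $\cE$ is a finite-dimensional submodule of $\Omega$. It is regular if the pair $(\pi,\pi')$ is tame. For all large $r$ it has a basis in $\Omega_r$, and its annihilator $\cE^\perp\subset\Omega_r^*$ has the following properties:
\begin{enumerate}
\item[(i)] it is closed under brackets;
\item[(ii)] $\cE^\perp=T_1\oplus T_2$, where $T_1$ annihilates the $\pd^\beta G$ and $T_2$ annihilates the $\pd^\beta F$, for $|\beta|\le r$.
\end{enumerate}
\end{Pro}

\begin{proof}
The spaces $\cA_1$ and $\cB_1$ are finite-dimensional because $\cC$ is. The map $\cA_1\to(\cA/\cC)/\cA_1$ induced by $\nabla_i$ is $K$-linear. Its tensor product with the identity of $\cB/\cC$ annihilates $\delta\cC$, since $\delta\cC$ is a submodule. By the minimality of $\cA_1$ the map is zero. So $\cA_1$ is a submodule, and likewise $\cB_1$ and $\cE$.

As a subquotient of $\cA$, the module $\cA_1$ is $\cL$-trivial. It is also the image of $\cC\otimes\cB_1^*$ under contraction with $\delta$, so it is $\cL'$-trivial by Lemma~\ref{triv}. In the same way $\cB_1$ is doubly trivial. If the pair is tame, then $\cC$, $\cA_1$ and $\cB_1$ are regular by Proposition~\ref{reg}, and hence so is $\cE$.

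Take $r$ so large that $\cC$ and $\cE$ have bases in $\Omega_r$. The contractions of $\delta\cC$ with linear forms span $\cA_1\oplus\cB_1$. Therefore
$$\cE^\perp=\{\xi\in\cC^\perp:\iota_\xi d\omega\in\cC\text{ for all }\omega\in\cC\cap\Omega_r\}.$$
These are the Cauchy characteristics of $\cC$. For such $\xi$ the operator $\operatorname{Lie}_\xi$ preserves $\cC\cap\Omega_r$, and (i) follows from $\iota_{[\xi,\xi']}=[\operatorname{Lie}_\xi,\iota_{\xi'}]$.

Finally, the images of $\cA$ and $\cB$ in $\Omega/\cE$ intersect trivially. So $\Omega_r/(\cE\cap\Omega_r)$ is the direct sum of the span of the $d(\pd^\beta F)$ and the span of the $d(\pd^\beta G)$. Dualizing gives (ii).
\end{proof}

\section{A convergence lemma}

Let $t\in\C$, $y\in\C^{m-1}$ and $S=\C\{y\}[[t]]$. Truncating an element of $S$ in $t$ gives a convergent series. The following is a version with parameters of the classical theorem of Briot and Bouquet, in the spirit of \cite{Ma}.

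\begin{Lem}\label{BB}
Let $f\in\big(\C\{t,y,\mu\}[1/t]\big)^b$, where $\mu\in\C^b$. Let $\wh\mu\in S^b$ vanish at the origin and satisfy $t\pd_t\wh\mu=f(t,y,\wh\mu)$. Assume that there is an invertible matrix $T$ over $S[1/t]$ such that
$$A=T^{-1}\big(f_\mu(t,y,\wh\mu)\,T-t\pd_tT\big)$$
has entries in $S$. Then $\wh\mu$ converges.
\end{Lem}

\begin{proof}
Replacing $T$ by a high truncation changes $A$ only by a multiple of $t$. So we may assume that $T$ and $T^{-1}$ have entries in $\C\{t,y\}[1/t]$. For large $n$ write $\wh\mu=P+t^nT\wh\eta$, where $P$ is a truncation of $\wh\mu$ of order so high that $\wh\eta\in tS^b$. By Taylor's formula, $\wh\eta$ solves an equation
$$\big(t\pd_t+n-A(0,y)\big)\eta=g_0(t,y)+t\,g_1(t,y,\eta),$$
where $g_1$ is holomorphic and $g_0$ has entries in $\C\{t,y\}[1/t]$. Since $\wh\eta\in tS^b$, the term $g_0$ is holomorphic and divisible by $t$.

For large $n$ the matrices $j+n-A(0,y)$, $j\ge1$, have inverses of norm at most $1$ on a fixed polydisc in $y$. The coefficients of $\wh\eta$ in $t$ are thus determined recursively on that polydisc. Their supremum norms are dominated by the coefficients of the solution of an equation $\eta=t\,g(t,\eta)$, where $g$ is a convergent majorant of $g_0/t+g_1$. That solution converges by the implicit function theorem.
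\end{proof}

\section{End of proof of Theorem~\ref{tech}}\label{end}

We keep the notation of \S\ref{diff}. In view of Proposition~\ref{cartan}, Theorem~\ref{tech} follows from the next statement, in which tameness is not assumed.

\begin{Pro}\label{engine}
If $\cE$ is regular, then the conclusion of Theorem~\ref{tech} holds. If in addition $\cA=\cB$, then $F\circ\sigma$ converges.
\end{Pro}

\begin{proof}
\emph{Step 1: choice of $\sigma$.}
Let $\omega=(\omega_1,\dots,\omega_b)$ be a basis of $\cE$, written as a column, with $\nabla_E\omega=A\omega$ and $\ord A\ge0$. Take $r$ so large that Proposition~\ref{cartan} applies, $\omega_i\in\Omega_r$, the entries of $A$ lie in $K_r$, and the given relations lie in $\cO_r$.

Split the scalar variables $U$ of $\cO_{r+1}$ into three groups $(U^1,U^2,U^3)$, so that $dU^1$ is a basis of $\Omega_r$ and $(dU^1,dU^2)$ is a basis of $\Omega_{r+1}$. Choosing a maximal minor of least order and reordering $U^1$, we can write
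$$\omega=a_0\,(I,\ a_1)\,dU^1,\qquad a_0\in GL_b(K_r),\quad\ord a_1\ge0.$$
Let $\xi_1,\dots,\xi_e$ be a basis of $\cE^\perp$ made of a basis of $T_1$ and a basis of $T_2$. The determinant $\Delta_1$ of their values on the last $e$ entries of $dU^1$ is nonzero.

By the Jacobian criterion \cite[\S30]{Mat}, $\fp_{r+1}$ is generated after localization by a tuple $Q$ of its elements whose differentials in $(x,U)$ are independent modulo $\fp_{r+1}$. Differentiating $Q(x,j^{r+1}u(x))=0$ shows that the $x$-columns of the Jacobian matrix are combinations of the $U$-columns. Hence $\pd Q/\pd U^3$ is a square matrix, and its determinant $\Delta$ is not in $\fp_{r+1}$. Fix $g_0\notin\fp_{r+1}$ with $g_0\fp_{r+1}\subset(Q)$.

Consider the finite list formed by $\Delta$, $\Delta_1$, $g_0$, $\det a_0$ and the nonzero entries of $A$, $a_0$, $a_1$ and $(\xi_iU^1_j)$. Write each member as a quotient of elements of $\cO_{r+1}$, and substitute $j^{r+1}u(x)$ in numerator and denominator. Choose $y^0\in\C^{m-1}$ so that none of the resulting series has lowest homogeneous part vanishing at $(1,y^0)$. Put
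$$\sigma(t,y)=\big(t,\ t(y^0+y)\big).$$
Under $\sigma$ the field $E$ corresponds to $t\pd_t$, and $\wh U=(j^{r+1}u)\circ\sigma$ has entries in $S$.

\smallskip\noindent\emph{Step 2: a convergent chart containing the formal solution.}
We have $\Delta(\sigma,\wh U)=t^a\cdot\text{unit}$ for some $a$. Let $n>2a$ be large and let $P$ be the truncation of $\wh U$ modulo $t^{n+1}$. Substitute
$$U^1=P^1+t^n\lambda^1,\qquad U^2=P^2+t^n\lambda^2,\qquad U^3=P^3+t^{n-a}\eta,$$
and write $\lambda=(\lambda^1,\lambda^2)$. The matrix $W=t^aQ_{U^3}(\sigma,P)^{-1}$ is holomorphic. By Taylor's formula, the equation $Q(\sigma,U)=0$ becomes
$$\eta+W\big(t^{-n}Q(\sigma,P)+Q_{(U^1,U^2)}(\sigma,P)\lambda+t^{n-2a}Q_2(t,y,\lambda,\eta)\big)=0,$$
with $Q_2$ holomorphic. Moreover $t^{-n}Q(\sigma,P)$ is divisible by $t$, since $Q(\sigma,\wh U)=0$. The implicit function theorem gives a convergent solution $U=\Gamma(t,y,\lambda)$. By its formal uniqueness,
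\begin{equation}\label{chart}
\wh U=\Gamma(t,y,\wh\lambda),\qquad\Gamma\equiv\wh U\pmod{t^{n-a}},
\end{equation}
for some $\wh\lambda$ with entries in $tS$.

For large $n$, \eqref{chart} shows that the substitution $(x,U)=(\sigma,\Gamma)$ turns each member of our list into $t^{\ord}$ times a unit of $\C\{t,y,\lambda\}$. As this applies to $g_0$, the substitution annihilates $\fp_{r+1}$. It annihilates no other element of $\cO_{r+1}$, as we see on setting $\lambda=\wh\lambda$. We may therefore regard the elements of $K_{r+1}$ as meromorphic functions of $(t,y,\lambda)$, and those of $\Omega_{r+1}$ as forms in $d\lambda$ with parameters $(t,y)$. The elements of $K_r$ do not depend on $\lambda^2$, because their differentials are combinations of $dU^1=t^nd\lambda^1$.

\smallskip\noindent\emph{Step 3: the first integrals of $\cE$ converge.}
The system $(I,a_1)\,d\lambda^1$ is holomorphic and has rank $b$ at the origin. It is integrable by Proposition~\ref{cartan}(i). The Frobenius theorem with parameters gives holomorphic first integrals $\mu=(\mu_1,\dots,\mu_b)$, depending on $(t,y,\lambda^1)$ and vanishing at $0$. If $\theta$ denotes the last $e$ entries of $\lambda^1$, we can use $(\mu,\theta)$ as coordinates in place of $\lambda^1$. Moreover $d\mu=B\omega$, where $B$ is invertible over $\C\{t,y,\lambda^1\}[1/t]$.

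We now express the total derivative along $E$ in the chart. On functions of $(t,y,\lambda^1)$ define
$$\mathbf E=t\pd_t+\sum_j\ell_j\,\pd_{\lambda^1_j},\qquad\ell_j=t^{-n}\big(EU^1_j-t\pd_tP^1_j\big)-n\lambda^1_j,$$
where $EU_\beta=\sum_ix_iU_{\beta+e_i}$. The $\ell_j$ belong to $\C\{t,y,\lambda\}[1/t]$. By \eqref{chart},
\begin{equation}\label{along}
(\mathbf Eg)(t,y,\wh\lambda)=t\pd_t\big(g(t,y,\wh\lambda^1)\big),\qquad g\in\C\{t,y,\lambda^1\}[1/t].
\end{equation}

On $K_r$ the operator $\mathbf E$ agrees with $E$. Indeed, their difference obeys the chain rule and annihilates $x$ and $U^1$, so it is a linear form on $\Omega_r$ vanishing on a basis. Extend $\mathbf E$ to forms by $\mathbf E(g\,dh)=(\mathbf Eg)\,dh+g\,d(\mathbf Eh)$. Then $\mathbf E\omega=A\omega$, and so
$$d(\mathbf E\mu)=\mathbf E(B\omega)=(\mathbf EB+BA)B^{-1}\,d\mu.$$
It follows that $\mathbf E\mu=f(t,y,\mu)$ is independent of $\theta$ and $\lambda^2$. Its poles lie on $t=0$, and $f_\mu B=\mathbf EB+BA$.

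Put $\wh\mu=\mu(t,y,\wh\lambda^1)$ and $T=B(t,y,\wh\lambda^1)$. By \eqref{along},
$$t\pd_t\wh\mu=f(t,y,\wh\mu),\qquad T^{-1}\big(f_\mu(t,y,\wh\mu)\,T-t\pd_tT\big)=A\circ\sigma.$$
The last matrix has entries in $S$. Hence $\wh\mu$ converges by Lemma~\ref{BB}.

If $\cA=\cB$, then $\cE=\Omega$ and $e=0$. In that case $\wh\lambda^1$ converges, and so does $F\circ\sigma$.

\smallskip\noindent\emph{Step 4: changing $F$ without changing $G$.}
Let $(\wh\mu,\wh\theta)$ be the new coordinates of $\wh\lambda^1$. After multiplication by a power of $t$, the $\xi_i$ become holomorphic vector fields in $\lambda^1$ with parameters $(t,y)$. They annihilate $\mu$, and $\det(\xi_i\theta_j)=t^c\cdot\text{unit}$ for some $c$. Let $\theta^c$ be the truncation of $\wh\theta$ modulo $t^{2c+1}$. The point $(\wh\mu,\theta^c)$ depends holomorphically on $(t,y)$. Let $F^c$ be the $F$-component of $\Gamma$ at this point. It converges, and $F^c\equiv F\circ\sigma$ modulo $t^{n-a}$ by \eqref{chart}.

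For $\tau\in\C^e$ write $\sum\tau_i\xi_i=X_1(\tau)+X_2(\tau)$ according to the decomposition $T_1\oplus T_2$. Starting from $(\wh\mu,\theta^c)$, follow the flow of $X_2(\tau)$ and then that of $X_1(\tau)$, each for time one. The $\theta$-coordinate of the endpoint is
$$\theta^c+J\tau+O(|\tau|^2),\qquad\det J=t^c\cdot\text{unit}.$$
Set it equal to $\wh\theta$, substitute $\tau=t^c\tau'$, and multiply by $t^{-c}J^{-1}$. Since $t^{2c+1}$ divides $\wh\theta-\theta^c$, the formal implicit function theorem yields a solution $\tau'(t,y)$ vanishing at $0$.

Consider the formal point reached after the first of the two flows. The flow of $X_2$ preserves $F$, so the $F$-component of $\Gamma$ at this point is $F^c$. The flow of $X_1$ preserves the $r$-jet of $G$ and leads to $\wh\lambda^1$, so the $G$-components of $\Gamma$ of order at most $r$ at this point are $(j^rG)\circ\sigma$. Each given relation $h_i$ lies in $\fp_r$ and hence vanishes on the chart. Thus $h_i(\sigma,F^c,(jG)\circ\sigma)=0$. Since $n$ can be taken arbitrarily large without changing $\sigma$, the proposition is proved.
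\end{proof}

\section{Maps which cannot be approximated}\label{fail}

The following proposition completes the proof of Theorem~\ref{B}. It makes no assumption on the orbit.

\begin{Pro}\label{euler}
Let $M$ be generic and somewhere of finite type. Let $f\not\equiv0$ be a holomorphic germ with $f(p)=0$ such that $\im(1/f)$ extends real-analytically to $M$ near $p$. Then the approximation property fails for a formal map from $(M,p)$ into a real-analytic submanifold of $\C^{N+1}$.
\end{Pro}

\begin{proof}
Take $p=0$, and let $\eta=1/f-1/\bar f$, a purely imaginary analytic function on $M$. After adding a constant to $1/f$ we have $\eta(0)=0$. Euler's series $\varepsilon(w)=\sum_{j\ge0}j!\,w^{j+1}$ satisfies $w^2\varepsilon'=\varepsilon-w$. For $w=\tau/(1+s\tau)$ this gives $\pd_s(e^s\varepsilon(w))=e^sw$. Since $f=\bar f/(1+\eta\bar f)$, we obtain the following formal identity on $M$:
$$e^{\eta/2}\varepsilon(f)-e^{-\eta/2}\varepsilon(\bar f)=e^{-\eta/2}\int_0^\eta\frac{e^s\bar f}{1+s\bar f}\,ds.$$
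The right-hand side converges and the left-hand side is purely imaginary. So both equal $2i\psi$, with $\psi$ real-analytic and real on $M$. Thus $H(Z)=(Z,\varepsilon(f(Z)))$ sends $M$ into
$$M'=\{(Z,W)\in M\times\C:\ \im(e^{\eta/2}W)=\psi\}.$$

Suppose that a convergent map $(h,g)$ sends $M$ into $M'$ and has the same $1$-jet as $H$. Then $h$ is an automorphism of $(M,0)$, and $g_0=g\circ h^{-1}-\varepsilon(f)$ satisfies $e^\eta g_0=\bar g_0$ on the complexification. If $g_0\ne0$, it follows that
$$Lg_0/g_0+L(1/f)=0$$
for all $L\in\cL\cup\cL'$. The same then holds for $L\in\fg$, and hence for every vector field, because $I_\Sigma\ne0$. For $L=E$ the first term has order $\ge0$ and the second has negative order, which is absurd. So $g_0=0$ and $\varepsilon(f)$ converges. This is impossible: on a suitable parametrized curve $f$ is a positive power of the parameter, and $\varepsilon$ diverges.
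\end{proof}

\begin{proof}[Proof of Corollary~\ref{hyp}]
The hypersurface is somewhere of finite type. At a point of finite type $\Sigma$ is empty and Theorem~\ref{A} applies. Otherwise use \eqref{normal}. If $\ell\ge2$, Proposition~\ref{euler} applies with $f=w$.

Let $\ell=1$. On $\Sigma=\{w=0\}$, with coordinates $(z,\chi)$, the unit $w/\bar w$ equals $v=(1+i\phi)/(1-i\phi)$. This function is nonconstant and equals $1$ for $z=0$ and for $\chi=0$. Equation \eqref{phi} reads $\varphi_\chi=0$, $\varphi_z=v_z/v$. Setting $\chi=0$ gives $\varphi_z=0$, whence $v\equiv1$, a contradiction. So the pair is tame, and the proof in \S\ref{red} applies.
\end{proof}

\section{Formal equivalences}\label{equiv}

\begin{proof}[Proof of Theorem~\ref{C}]
Take $p=0$ and let $\rho(Z,\zeta)$ be a complexified defining function of $M$. Let $\cP$ be the module over $\cM$ with generators $\alpha=(\alpha_1,\dots,\alpha_N)$ and $\beta=(\beta_1,\dots,\beta_N)$ and relations
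\begin{equation}\label{lin}
\nabla_L\alpha=0\ \ (L\in\cL),\qquad\nabla_{L'}\beta=0\ \ (L'\in\cL'),\qquad\rho_Z\alpha+\rho_\zeta\beta=0,
\end{equation}
where the derivatives of $\rho$ are evaluated at $(\pi,\bar\pi)$. By \cite[\S2]{BRZ}, $M$ is generic, finitely nondegenerate and of finite type on a dense open set. Applying elements of $\cL$ repeatedly to the last relation and using finite nondegeneracy, we see that $\beta$ alone generates $\cP$. By symmetry so does $\alpha$. Thus $\cP$ is doubly trivial, and it has finite dimension by Proposition~\ref{finite}.

We claim that it suffices to show that $\cP$ is regular. Let $H$ be a formal equivalence, with $H(0)=0$, and form $\Omega$ for $F=H\circ\pi$ and $G=\bar H\circ\bar\pi$. We have $\rho'(H(Z),\bar H(\zeta))=a(Z,\zeta)\rho(Z,\zeta)$ with $a$ invertible. Differentiating this identity and using $d\rho'(F,G)=0$, we find that
$$\alpha=(H_Z\circ\pi)^{-1}dF,\qquad\beta=(\bar H_\zeta\circ\bar\pi)^{-1}dG$$
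satisfy \eqref{lin}. Hence $\wh K\otimes\Omega$ is a quotient of $\wh K\otimes\cP$, and $\cA=\cB=\cE=\Omega$. If $\cP$ is regular, Proposition~\ref{engine} shows that $H\circ\pi\circ\sigma$ converges. As $\pi\circ\sigma$ has generic rank $N$, Theorem~\ref{gab}(ii) shows that $H$ converges.

In case (i), $\cP$ is regular by Proposition~\ref{reg}.

For the other cases, note that $\cP$ is defined over the field $\cM_O$ of meromorphic functions on a small polydisc $O$. Outside a hypersurface of $O$, the local holomorphic solutions of \eqref{lin} form a space of dimension $\dim\cP$. At a general real point $q$ this space is $\C\otimes\hol(M,q)$. So $\dim\cP=\dim_\R\hol(M,q)$ for $q$ in a dense open subset of a neighborhood of $p$. It follows that $\dim\cP$ is locally constant in $p$, hence constant on $M$. In case (iii) we conclude that $\cP=0$.

In case (ii), let $q$ be a general real point of $O$ and $X\in\hol(M,q)$. For small real $s$ the map $\exp(sX)$ is algebraic. This is the theorem of \cite{BER96} that local biholomorphisms between holomorphically nondegenerate real-algebraic generic submanifolds of finite type are algebraic. Let $g_s$ be a component of $(\exp(sX)-\mathrm{id})/s$. For some $D$, the monomials in $(Z,g_s(Z))$ of degree at most $D$ are linearly dependent for uncountably many $s$. This condition is analytic in $s$, so it holds for $s=0$. Thus $X$ is algebraic.

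Evaluation on a basis of solutions at $q$ now embeds $\cP$, as a differential module over $\cM_O$, in a power of a finite extension of $\cM_O$. Writing $x=(t,ty)$, we embed that extension in a field of Puiseux series in $t$ over an algebraic closure of $\C(y)$. There $\ord$ is the $t$-adic valuation, and $E=t\pd_t$ does not decrease it. Hence all sequences $\nabla_E^j\omega$ are bounded, and $\cP$ is regular.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gen}]
The submanifold $\im w_j=|z|^{2j}$, $1\le j\le2N-m$, with $z\in\C^{m-N}$, is generic, finitely nondegenerate and of finite type at $0$. These properties follow from the nonvanishing of certain determinants, which are rational functions of a finite jet of the parametrization. For large $k$ they therefore hold for all $k$-jets outside a proper algebraic set $B_0$.

Suppose that some $X\in\hol(M,q)$ has $X(q)\ne0$. Straightening $X$, we can write every parametrization of $M$ at $q$ as
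$$h\big(\psi_1e_1+\gamma(\psi_2,\dots,\psi_m)\big).$$
Here $h$ is holomorphic, $\psi$ is a local diffeomorphism of $(\R^m,0)$, and $\gamma$ maps $(\R^{m-1},0)$ to $(\C^N,0)$. Since $N\le m-1$, the $k$-jets of such maps depend polynomially on $mk^m/m!+O(k^{m-1})$ real parameters. The space of all $k$-jets has dimension $2Nk^m/m!+O(k^{m-1})$. For large $k$ the Zariski closure $B_1$ of these jets is thus a proper subset. It is invariant under reparametrization.

If condition (iii) of Theorem~\ref{C} fails, the jets of $M$ lie in $B_1$ on a nonempty open set. By analyticity they then lie in $B_1$ everywhere. So $B=B_0\cup B_1$ has the required property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{keq}]
A convergent map which sends $M$ into $M'$ and has the $1$-jet of a formal equivalence is a biholomorphic equivalence. So it suffices to pass from $k$-equivalences to formal ones, which we do following Zaitsev \cite{Za}.

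For $k>\kappa$, let $S_k^\kappa$ be the set of $\kappa$-jets of $k$-equivalences between $(M,p)$ and $(M',p')$. It is either empty or a coset of the group of $\kappa$-jets of $k$-equivalences of $(M,p)$ with itself. That group is the image of a real algebraic group, hence a Lie group with finitely many components. A decreasing sequence of such groups is stationary, so $S^\kappa_k$ equals a fixed set $S^\kappa$ for large $k$. The truncation maps $S^{\kappa+1}\to S^\kappa$ are then onto. Therefore every element of $S^\kappa$ is the $\kappa$-jet of a formal equivalence.
\end{proof}

\end{document}
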